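# Constant-Factor Maximin Shares for Subadditive Valuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that indivisible goods can always be allocated among agents with monotone subadditive valuations so that every agent receives at least $1/9$ of her maximin share. Whether any constant is possible was open. The best previous guarantee was $\Omega(1/\log^* n)$ for $n$ agents, and no guarantee above $1/2$ is possible. We also obtain a constant fraction of the anyprice share for arbitrary entitlements, and a polynomial-time algorithm that attains a constant fraction of the maximin share using demand queries.

## 1. Introduction

There are $n$ agents and a set $M$ of $m$ indivisible goods. Agent $i$ has a valuation $v_i:2^M\to\mathbb R_{\ge0}$ with $v_i(\varnothing)=0$. Throughout, valuations are monotone and *subadditive*: $v_i(S\cup T)\le v_i(S)+v_i(T)$. An *allocation* is a tuple of disjoint sets $(A_1,\dots,A_n)$. Leftover items may be assigned arbitrarily.

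The *maximin share* (MMS) $\mu_i$ is the largest $t$ such that $M$ contains $n$ disjoint sets, each worth at least $t$ to agent $i$ [2]. For an entitlement $b\in(0,1]$, the *anyprice share* $\mathrm{APS}_i(b)$ is the largest $t$ such that some distribution on sets worth at least $t$ contains each item with probability at most $b$ [1]. Clearly $\mathrm{APS}_i(1/n)\ge\mu_i$.

A basic question in fair division is when every agent can be guaranteed a fraction of her MMS that does not vanish as the instance grows. Our starting point is the work of Li, Wang and Wu [13], who obtain such guarantees in expectation for additive agents, even when the agents arrive online. Chawla et al. [3] obtain them with constant probability for online submodular agents, and rule them out for online XOS agents.

For subadditive goods, the question has been open **even when all valuations are known in advance** [6, 12, 14]. The known guarantees were as follows.

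| Reference | Fraction of MMS |
|---|---|
| Ghodsi, HajiAghayi, Seddighin, Seddighin, Yami [10] | $\Omega(1/\log m)$ |
| Seddighin, Seddighin [15] | $\Omega(1/(\log n\log\log n))$ |
| Feige, Huang [9] | $\Omega(1/\log n)$ |
| Seddighin, Seddighin [16] | $\Omega(1/(\log\log n)^2)$ |
| Feige [6] | $\Omega(1/\log\log n)$ |
| Li, Sun [12] (November 2026) | $\Omega(1/\log^* n)$ |

No fraction above $1/2$ is possible [10], and $1/2$ is attainable for at most four agents [4]. For arbitrary entitlements, the best guarantee we know of is a $(1-o(1))\log\log m/\log m$ fraction of the APS, due to Feige and Grinberg [8].

### Results

**Theorem 1.** Every instance with subadditive valuations has an allocation in which
$$v_i(A_i)\ \ge\ \tfrac19\,\mathrm{APS}_i(1/n)\ \ge\ \tfrac19\,\mu_i\qquad\text{for every agent } i.$$

**Theorem 2.** Let $b_1,\dots,b_n>0$ be entitlements with $\sum_i b_i\le1$, and let $\delta_i=\max_e v_i(\{e\})$.

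- (a) Some allocation gives every agent $i$ at least $\mathrm{APS}_i(b_i)/6-\delta_i/2$.
- (b) Some allocation gives every agent $i$ at least $\mathrm{APS}_i(b_i)/87$.

A *demand query* specifies item prices $p\ge0$ and returns a set maximizing $v_i(T)-p(T)$, with ties broken by a fixed rule.

**Theorem 3.** There is a randomized algorithm using value and demand queries that, with probability at least $1-\varepsilon$, finds an allocation giving every agent at least $2^{-14}\mu_i$. Its expected running time is polynomial in $n$, $m$, the bit length of the values, and $\log(1/\varepsilon)$.

These theorems concern the offline problem. Section 7 gives consequences for randomized allocations and for online arrivals.

### The idea

Feige [6] showed that it suffices to serve all agents using a constant number of copies of each item. Earlier constructions serve a fraction of the agents with one copy and then repeat, so the number of copies grows with $n$. We use two copies, which correspond to the two sides of one linear program.

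Take an MMS bundle, and let $\tau$ be the fractional packing number of its subsets worth at least two thirds of the MMS. Suppose for illustration that $\tau$ is the same for all bundles of all agents.

- The primal solution gives each agent $\tau$ times as many valuable sets as she started with. Randomized rounding then serves all but $n/\tau$ agents.
- The dual solution puts weights of total $\tau$ on the bundle, such that deleting weight less than $1$ leaves a third of the MMS. An exchange argument then serves any $n/\tau$ agents.

The two bounds meet whatever $\tau$ is. In general $\tau$ varies between agents and between bundles, so we need a rounding scheme with individually prescribed failure probabilities.

## 2. Preliminaries

For a function $w$ on items, write $w(S)=\sum_{e\in S}w(e)$. A *packing* is a function $y:2^M\to\mathbb R_{\ge0}$ with $\sum_{P\ni e}y(P)\le1$ for every item $e$. Its *weight* is $\sum_Py(P)$, and its *bundles* are the sets with $y(P)>0$. Thus agent $i$ has a packing of weight $1/b$ whose bundles are worth at least $\mathrm{APS}_i(b)$.

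For all prices $p\ge0$, a packing satisfies
$$\sum_P y(P)\,p(P)\le p(M).\tag{1}$$
In particular, the bundles meeting a given set of $r$ items have total weight at most $r$.

**Lemma 4 (splitting).** Let $a>0$. If every item of $P$ is worth at most $\delta$ and $v(P)\ge ka+(k-1)\delta$, then $P$ contains $k$ disjoint sets, each worth at least $a$.

*Proof.* An inclusion-minimal subset worth at least $a$ is worth less than $a+\delta$. Removing it lowers the value of $P$ by less than $a+\delta$. Repeat. ∎

The next lemma is the case $d=2$ of Feige's theorem [6, Theorem 1]. We include his argument for completeness.

**Lemma 5 (Feige).** Suppose every item lies in at most two of the sets $S_1,\dots,S_n$, and every item of $S_i$ is worth at most $\gamma_i\ge 0$ to agent $i$. Then there are disjoint sets $A_i\subseteq S_i$ with $v_i(A_i)\ge(v_i(S_i)-\gamma_i)/2$.

*Proof.* Consider the game in which an agent with valuation $v$ and an opponent alternately take items of $S$. Let $f(S)$ and $g(S)$ be the values she can guarantee when moving first and second, respectively.

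She can still guarantee $g(S)$ if the opponent may pass. She pretends that he took some free item, and treats a later real pick of that item as another pass. In particular, $f(S)\ge g(S)$.

When moving second, she can use the opponent's optimal strategy to hold the first player to a set of $v$-value at most $f(S)$. By subadditivity, $g(S)\ge v(S)-f(S)$. Hence $f(S)\ge v(S)/2$, and for nonempty $S$,
$$g(S)=\min_{e\in S}f(S\setminus\{e\})\ge\tfrac12\Big(v(S)-\max_{e\in S}v(\{e\})\Big).$$

Now pass a token among the agents. The holder $i$ takes a free item of $S_i$, if there is one. If she takes an item that also lies in another set $S_j$, the token goes to $j$. Otherwise it goes to any agent whose set still has a free item. Whenever an agent loses an item, she moves next. She therefore faces an opponent who alternates with her and may pass, and she can secure $g(S_i)$. ∎

## 3. Two allocation lemmas

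### Rounding with prescribed failure probabilities

The first lemma builds on Feige's guiding graph [5] and its extension by Seddighin and Seddighin [16]. Here the degree of a vertex may depend on both the agent and the sampled set.

**Lemma 6.** Suppose each agent $i$ has a finitely supported distribution $\nu_i$ on pairs $(T,D)$, where $T\subseteq M$ satisfies $v_i(T)\ge a_i$ and $D$ is a positive integer. Suppose that
$$\kappa:=\max_{e\in M}\ \sum_i\mathbb E_{\nu_i}\big[(D-1)\mathbf 1_{\{e\in T\}}\big]<1 .$$
Then there is a random allocation in which each $A_i$ is contained in a set $T$ from the support of $\nu_i$, and
$$\Pr[v_i(A_i)<a_i/2]\le\mathbb E_{\nu_i}[1/D]\qquad\text{for every } i.$$

*Proof.* **A random tree.** We build a possibly infinite tree with two kinds of nodes, called *tables* and *delegates*. Each delegate represents an agent. Each table is adjacent to exactly one delegate of every agent. A delegate of agent $i$ has an independent label $(T,D)\sim\nu_i$ and is adjacent to exactly $D$ tables.

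Start from a table $o$ and attach one delegate of each agent. A newly created delegate of agent $i$ with label $(T,D)$ gets $D-1$ child tables. Each of these gets new child delegates of the $n-1$ agents other than $i$, and so on. Finally, give every table an independent uniform *tag* in $[0,1]$.

For an item $e$, let $\mathcal F_e$ be the forest obtained by deleting all delegates whose set $T$ does not contain $e$. Fix a table $x$. The expected number of tables that lie $2h$ levels below $x$ and are joined to $x$ in $\mathcal F_e$ is at most $\kappa^h$. So almost surely only finitely many descendants of $x$ are joined to it. The tree is countable and locally finite, and every component of $\mathcal F_e$ has a topmost node. Hence almost surely all components of all the forests $\mathcal F_e$ are finite.

**An allocation at every table.** In each component of $\mathcal F_e$, call the table with the smallest tag the *sink*. The sink leaves $e$ unassigned. Every other table of the component gives $e$ to the next delegate on its path to the sink. Doing this for all items defines an allocation at every table. We output the allocation at $o$.

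**Each delegate fails at most once.** Consider a delegate $u$ of agent $i$ with label $(T,D)$, and an item $e\in T$. Exactly one of the $D$ tables adjacent to $u$ lies on the path from $u$ to its sink in $\mathcal F_e$. The other $D-1$ tables reach the sink through $u$, so they give $e$ to $u$.

Consequently, the sets that $u$ receives at any two of its tables have union $T$. By subadditivity, $u$ receives value less than $a_i/2$ at no more than one table.

**Symmetry.** Let $u$ be the delegate of agent $i$ at $o$, and condition on its label $(T,D)$. Deleting $u$ leaves $D$ branches. Each consists of a table with independent delegates of the other $n-1$ agents, grown by the same rule. So the branches, including the one containing $o$, are independent and identically distributed.

The allocation rule depends only on the tree, its labels and its tags. It does not depend on which table is $o$. Thus $u$ is equally likely to fail at each of its $D$ tables. These events are mutually exclusive, so each has conditional probability at most $1/D$. Averaging over the label completes the proof. ∎

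### Allocating almost all of a bundle

The second lemma is an exchange argument, in the spirit of those used for XOS valuations in [10].

**Lemma 7.** Let $F$ be a set of agents, each with a nonzero packing $y_i$. For every bundle $P$ of $y_i$, let $w_{i,P}:P\to\mathbb R_{\ge0}$ have total $\tau_{i,P}>0$. Put
$$R_i=\sum_P\frac{y_i(P)}{\tau_{i,P}}.$$
If $\sum_{i\in F}1/R_i\le1$, then there are bundles $P_i$ of $y_i$ and disjoint sets $B_i\subseteq P_i$ such that $w_{i,P_i}(P_i\setminus B_i)<1$ for every $i\in F$.

*Proof.* A *state* consists of a set $I\subseteq F$ of active agents, a bundle $P_i$ of $y_i$ for each $i\in I$, and disjoint sets $B_i\subseteq P_i$. Its potential is
$$\Phi=\sum_{i\in I}\frac{1-w_{i,P_i}(P_i\setminus B_i)}{R_i\,\tau_{i,P_i}}.$$
There are finitely many states. Choose one that maximizes $\Phi$ and, subject to this, minimizes $|I|$. Every summand is positive, since otherwise we could deactivate that agent. It remains to show that $I=F$.

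Suppose $j\in F\setminus I$. Give each item $e\in B_i$ the price $p(e)=w_{i,P_i}(e)/(R_i\tau_{i,P_i})$, and give all other items price zero. By (1),
$$\sum_Py_j(P)\,p(P)\ \le\ p(M)\ \le\ \sum_{i\in I}\frac1{R_i}\ <\ 1\ =\ \sum_Py_j(P)\,\frac1{R_j\tau_{j,P}}.$$
So some bundle $P$ of $y_j$ has $p(P)<1/(R_j\tau_{j,P})$.

Activate $j$ with $P_j=B_j=P$, and replace every other $B_i$ by $B_i\setminus P$. The new summand is $1/(R_j\tau_{j,P})$, while the old summands decrease by exactly $p(P)$ in total. Thus $\Phi$ increases, a contradiction. ∎

## 4. Two copies of each item suffice

**Proposition 8.** Suppose each agent $i$ has a packing $y_i$ of weight $N_i>0$ whose bundles are worth at least $t_i>0$ to her, and $\sum_i1/N_i\le1$. Then there are sets $S_i$, each contained in a bundle of $y_i$, such that $v_i(S_i)\ge t_i/3$ and every item lies in at most two of the sets.

*Proof.* For each agent $i$ and each bundle $P$ of $y_i$, let
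$$\mathcal T_{i,P}=\{T\subseteq P:\ v_i(T)\ge 2t_i/3\}.$$
This family contains $P$ and does not contain $\varnothing$. Let $z_{i,P}$ be a maximum-weight packing supported on it, and let $\tau_{i,P}\in[1,m]$ be its weight. By linear programming duality, there is $w_{i,P}:P\to\mathbb R_{\ge0}$ with
$$w_{i,P}(P)=\tau_{i,P},\qquad w_{i,P}(T)\ge1\quad\text{for all }T\in\mathcal T_{i,P}.\tag{2}$$
Define $R_i$ as in Lemma 7.

**First copy.** Define $\nu_i$ as follows. Choose $P$ with probability $y_i(P)/N_i$. Then choose $T$ with probability $z_{i,P}(T)/\tau_{i,P}$, and set $D=\lceil\tau_{i,P}\rceil$.

Given $P$, each item of $P$ lies in $T$ with probability at most $1/\tau_{i,P}$. Therefore, for every item $e$,
$$\mathbb E_{\nu_i}\big[(D-1)\mathbf 1_{\{e\in T\}}\big]\le\sum_{P\ni e}\frac{y_i(P)}{N_i}\cdot\frac{\lceil\tau_{i,P}\rceil-1}{\tau_{i,P}}<\frac1{N_i}.$$
Hence $\kappa<1$, and Lemma 6 applies with $a_i=2t_i/3$. Let $(A_i)$ be the resulting allocation, and let $F=\{i:v_i(A_i)<t_i/3\}$. Then
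$$\Pr[i\in F]\le\mathbb E_{\nu_i}[1/D]\le\frac{R_i}{N_i},\qquad\text{so}\qquad \mathbb E\sum_{i\in F}\frac1{R_i}\le\sum_i\frac1{N_i}\le1.$$
Fix an outcome with $\sum_{i\in F}1/R_i\le1$.

**Second copy.** Apply Lemma 7 to $F$. It gives disjoint sets $B_i\subseteq P_i$ with $w_{i,P_i}(P_i\setminus B_i)<1$. By (2), $v_i(P_i\setminus B_i)<2t_i/3$. Subadditivity gives $v_i(B_i)>t_i/3$.

Take $S_i=A_i$ for $i\notin F$ and $S_i=B_i$ for $i\in F$. ∎

In the remaining proofs we ignore agents whose share is zero.

**Proof of Theorem 1.** Let $t_i=\mathrm{APS}_i(1/n)$, witnessed by a packing of weight $n$. While some remaining agent $i$ values a remaining item at $t_i/9$ or more, give it to her and remove both.

Suppose this happens $r$ times. At most $n-r$ agents remain. After discarding bundles that meet the removed items, each has a packing of weight at least $n-r$. Proposition 8 followed by Lemma 5 gives each of them value at least
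$$\frac12\Big(\frac{t_i}3-\frac{t_i}9\Big)=\frac{t_i}9.\qquad∎$$

**Proof of Theorem 2(a).** Apply Proposition 8 with $N_i=1/b_i$ and $t_i=\mathrm{APS}_i(b_i)$, and then apply Lemma 5. ∎

## 5. Arbitrary entitlements: proof of Theorem 2(b)

With unequal entitlements, removing one agent and one item can lower another agent's share. Valuable single items therefore need a separate argument.

Order the agents so that $b_1\ge\dots\ge b_n$, and scale valuations so that $\mathrm{APS}_j(b_j)=87$. We must give every agent value at least $1$. Let $L_j=\{e:v_j(\{e\})\ge1\}$.

**Step 1: mark items.** Process the agents in order, placing each in one of two sets $G$ and $U$. At the turn of agent $j$, let $Y_j$ be the set of items marked so far, and let $\beta_j=\sum_{i\in U,\ i<j}b_i$. If
$$|L_j\setminus Y_j|>\frac{3\beta_j}{4b_j},\tag{3}$$
put $j$ in $G$, mark an item $g_j\in L_j\setminus Y_j$, and set its price to $p(g_j)=b_j$. Otherwise put $j$ in $U$. Unmarked items have price zero.

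If $U$ is empty, give $g_j$ to each $j$ and stop. Otherwise let $\beta=\sum_{j\in U}b_j>0$, and note that $p(M)\le1-\beta$.

**Step 2: find cheap bundles for $U$.** Fix $j\in U$. Every item of $Y_j$ has price at least $b_j$, and (3) failed. Hence
$$b_j|L_j|\le p(L_j)+3\beta/4.$$

Take a packing of weight $1/b_j$ whose bundles are worth at least $87$, and discard the bundles meeting $L_j$. Since $87=4\cdot21+3$, Lemma 4 splits each remaining bundle into four disjoint sets worth at least $21$. Give each the weight of the bundle it came from. The result is a packing on $M\setminus L_j$ of weight at least $4(1/b_j-|L_j|)$.

Now discard the sets of price greater than $b_j/4$. By (1), their total weight is at most $4p(M\setminus L_j)/b_j$. The remaining weight is at least
$$\frac4{b_j}\Big(1-b_j|L_j|-p(M\setminus L_j)\Big)\ \ge\ \frac4{b_j}\Big(1-p(M)-\frac{3\beta}4\Big)\ \ge\ \frac\beta{b_j}.$$
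Since $\sum_{j\in U}b_j/\beta=1$, Proposition 8 and Lemma 5 apply to $U$. They give disjoint sets $A_j\subseteq M\setminus L_j$ with
$$v_j(A_j)\ge\frac{7-1}2=3,\qquad p(A_j)\le\frac{b_j}4\qquad(j\in U).$$
Let $C=\bigcup_{j\in U}A_j$.

**Step 3: the agents of $G$ claim items.** In order, each $j\in G$ claims either one item of $L_j\setminus C$ or two items of $L_j\cap C$. She may not claim an item claimed earlier. If $g_j$ is unclaimed and outside $C$, she must claim it. We show that a claim is always available.

Let $d=|Y_j\cap C|$. By the rule, every item of $Y_j\setminus C$ has been claimed before the turn of $j$, each as a single-item claim. This accounts for all but $d$ of the $|Y_j|$ earlier agents of $G$. So at most $2d$ claimed items lie outside $Y_j$.

If $d=0$ and $g_j\notin C$, then $j$ can claim $g_j$. Otherwise
$$d^+:=|(Y_j\cup\{g_j\})\cap C|\ge\max\{d,1\}.$$
Each of these $d^+$ items has price at least $b_j$. None lies in a set $A_i$ with $i>j$, because such a set has price at most $b_i/4<b_j$. Therefore
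$$d^+b_j\le\sum_{i\in U,\ i<j}p(A_i)\le\beta_j/4 .$$
By (3), $|L_j\setminus Y_j|\ge3d^++1\ge2d+2$. So $L_j$ contains two unclaimed items. Either one is outside $C$ or both are in $C$, and $j$ can make a claim.

**Step 4: resolve overlaps.** Agents who claimed a single item keep it. The claimed pairs and the sets $A_j$, $j\in U$, lie in $C$ and use each item at most twice. Apply Lemma 5 to them, using the valuation $S\mapsto|S|$ for the agents who claimed pairs.

Each such agent $j$ keeps at least one item, which lies in $L_j$. Each agent of $U$ keeps value at least $(3-1)/2=1$. ∎

## 6. A polynomial-time algorithm

Two steps of Section 4 are not evidently efficient: the packing program and the game in Lemma 5. We approximate the first by the standard multiplicative-weights method. We avoid the second by splitting the items at random before either allocation is computed.

A demand query can be restricted to a subset of items by pricing all other items above $v(M)$.

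**Lemma 9.** Given $Q\subseteq M$ with $V=v(Q)>0$, a deterministic polynomial-time algorithm finds a positive integer $\tau(Q)\le4m+1$ together with:

- (a) weights $w\ge0$ on $Q$, of total $\tau(Q)$, such that every $B\subseteq Q$ with $w(Q\setminus B)<1$ is worth at least $V/3$;
- (b) a distribution on subsets of $Q$ worth at least $V/3$ that contains each item with probability at most $5/\tau(Q)$.

*Proof.* Let $\ell=\lceil\log_2(2m)\rceil$. For $k=1,2,\dots$, set counters $c_e=0$ for $e\in Q$ and run up to $k\ell$ rounds. In each round, let
$$W=\sum_{e\in Q}2^{c_e},\qquad w(e)=k\,2^{c_e}/W,$$
and query a set $T\subseteq Q$ maximizing $v(T)-Vw(T)/3$.

If the maximum is at most $V/3$, stop and output $\tau(Q)=k$ and $w$. Every subset of weight less than $1$ is then worth less than $2V/3$, which proves (a).

Otherwise $v(T)>V/3$ and $w(T)<2$. Record $T$ and increase the counters of its items by one. This multiplies $W$ by less than $1+2/k$.

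If all $k\ell$ rounds are completed, then $2^{c_e}\le m\exp(2\ell)$, so $c_e\le4\ell$ for every $e$. The uniform distribution on the recorded sets then contains each item with probability at most $4/k$. These sets are nonempty, so $k\le4m$. Hence the algorithm stops by $k=4m+1$.

For (b), if $\tau(Q)\ge5$, use the distribution from $k=\tau(Q)-1$. Otherwise use the point mass on $Q$. ∎

**Proposition 10.** Suppose we are given, for each of $n$ agents, $80n$ disjoint bundles worth at least $t_i>0$ to her. Then an allocation giving every agent at least $t_i/12$ can be found in expected polynomial time.

*Proof.* **Split the items.** Put each item independently and uniformly in $M_1$ or $M_2$. For a bundle $P$ of agent $i$, call $P\cap M_s$ a *good half* if it is worth at least $t_i/2$ to her. Apply Lemma 9 to all good halves.

Let $P$ be a uniformly random bundle of agent $i$. The sets $P\cap M_1$ and $P\cap M_2$ have the same distribution, and at least one is good. So each is good with probability at least $1/2$. Let $k_i$ be an integer median of $\tau(P\cap M_s)$, conditioned on this half being good. This conditional distribution does not depend on $s$. Consider two counts:

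1. the number of her good halves in $M_1$ with $\tau\ge k_i$;
2. the number of her good halves in $M_2$ with $\tau\le k_i$.

Each has mean at least $20n$. Each is a sum of independent indicators, because her bundles are disjoint. By the Chernoff bound, all $2n$ counts are at least $10n$ with probability at least $1-2n\exp(-5n/2)>4/5$.

The algorithm need not know the medians. It searches for any integers $1\le k_i\le4m+1$ that make all counts at least $10n$, and resamples the split if there are none. Fix such a split and such integers.

**Allocate $M_1$.** Agent $i$ picks uniformly one of $10n$ halves of the first kind. She samples $T$ from its distribution in Lemma 9(b) and sets $D=k_i$. Then $v_i(T)\ge t_i/6$, and each item lies in $T$ with probability at most $1/(2nk_i)$. So Lemma 6 applies with $\kappa\le1/2$.

Its allocation can be sampled efficiently. Generate one tree lazily, exploring only the component of $o$ in each forest $\mathcal F_e$. Each such component has at most $1/(1-\kappa)\le2$ tables in expectation. The tags can be replaced by a random order on the explored tables.

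Let $F$ be the set of agents who receive less than $t_i/12$. Since $\Pr[i\in F]\le1/k_i$, we have $\sum_{i\in F}k_i\le5n$ with probability at least $4/5$. Resample until this holds.

**Allocate $M_2$.** Run the exchange argument on $F$, starting with no active agents. An active agent $i$ has a half $Q_i$ of the second kind, its weights $w_i$ from Lemma 9(a), and a set $B_i\subseteq Q_i$. The sets $B_i$ are disjoint. Use the potential
$$\Phi=\sum_{i\text{ active}}\big(1-w_i(Q_i\setminus B_i)\big)\le n.$$

Price each $e\in B_i$ at $w_i(e)$, and all other items at zero. The total price is at most $\sum_{i\in F}k_i\le5n$. An inactive agent of $F$ has $10n$ disjoint halves of the second kind, so one has price at most $1/2$. Activate her, give her that entire half, and remove its items from the other agents. Then deactivate all agents whose summands are nonpositive.

Each such step raises $\Phi$ by at least $1/2$. After at most $2n$ steps, every agent of $F$ is active with a positive summand. By Lemma 9(a), she has value at least $t_i/6$. ∎

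**Proof of Theorem 3.** We use Feige's welfare theorem [5]: for subadditive valuations with demand queries, a randomized polynomial-time algorithm finds an allocation whose expected total value is at least half the maximum. A single run therefore attains a quarter of the maximum with constant probability, and repetition makes the failure probability exponentially small.

Let $s_i$ be the value of agent $i$'s $n$-th best single item, or zero if $m<n$. Then $s_i\le\mu_i\le ms_i$, since some MMS bundle avoids her best $n-1$ items. We can thus detect and delete the agents with zero MMS. This does not lower any other MMS, so assume all $s_i$ are positive.

Fix an agent $i$. For $t>0$, let $L(t)$ be the set of items worth at least $t$ to her, and let $a=|L(t)|$. Call $t$ *certified* if $a\ge n$, or if we have found $80(n-a)$ disjoint subsets of $M\setminus L(t)$, each worth at least $t$.

We show that any $t\le\mu_i/644$ can be certified with high probability. Suppose $q=n-a>0$. At least $q$ MMS bundles avoid $L(t)$. Run the welfare algorithm on $M\setminus L(t)$ with $q$ agents who all have valuation $v_i$. With high probability, we obtain $q$ disjoint sets of total value at least $q\mu_i/4\ge161qt$.

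From each set, repeatedly remove minimal subsets worth at least $t$. Each removed subset is worth less than $2t$, and each of the $q$ remainders is worth less than $t$. By subadditivity, at least $80q$ subsets are removed. This certifies $t$.

Try $t=ms_i2^{-h}$ for $h=0,1,\dots,\lceil\log_2(644m)\rceil$, and let $t_i$ be the largest value certified. With $O(\log(2n/\varepsilon))$ repetitions per trial, all agents have $t_i\ge\mu_i/1288$ with probability at least $1-\varepsilon$.

While some remaining agent $i$ values a remaining item at $t_i$ or more, give it to her and remove both. Suppose this happens $r$ times. For a remaining agent $i$, all items of $L(t_i)$ have been removed, so $a\le r<n$. At least
$$80(n-a)-(r-a)\ge80(n-r)$$
of her certified sets are intact. Apply Proposition 10 to the remaining $n-r$ agents. Every agent receives at least $t_i/12\ge\mu_i/15456>2^{-14}\mu_i$. ∎

## 7. Consequences and the remaining gap

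**Fairness ex post and ex ante.** An agent's *maximum expectation share* (MES) is the largest average value of the parts in a partition of $M$ into $n$ parts. Feige [7] converts any rule guaranteeing $\rho$-MMS for subadditive valuations into a lottery that keeps this guarantee and also gives $\min\{\rho/(2+\rho),1/4\}$ of the MES in expectation. Theorem 1 therefore yields the following.

**Corollary 11.** For subadditive valuations, there is a random allocation that gives every agent at least $1/9$ of her MMS in every outcome, and at least $1/19$ of her MES in expectation.

**Online arrivals.** In the arrival model of [13], subadditive agents admit no constant guarantee with constant probability [3]. By Theorem 1, this obstruction is caused by the online model. Knowing a population from which the agents come removes it, up to the value of one item. Prior information of a related kind is studied in [11].

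**Corollary 12.** Let $k$ be a positive integer. Suppose the $n$ arriving agents are distinct members of a known population of $kn$ subadditive agents, selected and ordered by an adaptive adversary. A deterministic online algorithm gives each arriving agent at least $\mu_i/(6k)-2\delta_i/3$, where $\mu_i$ is her MMS for $n$ agents.

*Proof.* Applying Lemma 4 to her MMS bundles shows that $\mathrm{APS}_i(1/(kn))\ge\mu_i/k-\delta_i$. Apply Theorem 2(a) to the whole population in advance, and give each agent her bundle when she arrives. ∎

**The optimal constant.** The best universal MMS fraction for subadditive valuations now lies in $[1/9,1/2]$. It must also be the reciprocal of an integer.

To see this, take an instance with positive shares whose best fraction is $\rho<1/k$. Redefine $v_i(S)$ as the least number of sets of original value at most $\rho\mu_i$ needed to cover $S$, capped at $k+1$. The new valuations are subadditive, every MMS equals $k+1$, and every allocation gives some agent value at most $1$. So the universal fraction is at most $1/(k+1)$.

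The optimal constant is therefore one of $1/2,1/3,\dots,1/9$. We leave open which one.

## References

1. M. Babaioff, T. Ezra, U. Feige. Fair-share allocations for agents with arbitrary entitlements. *Mathematics of Operations Research*, 2024.
2. E. Budish. The combinatorial assignment problem: approximate competitive equilibrium from equal incomes. *Journal of Political Economy*, 2011.
3. S. Chawla, Z. Huang, P. Kulkarni, R. Mehta, P. Shahkar. Single-or-Sample: online fair allocation for combinatorial agents. arXiv:2609.32286.
4. G. Christodoulou, V. Christoforidis, S. Mastrakoulis, A. Sgouritsa. Maximin share guarantees for few agents with subadditive valuations. IJCAI 2025.
5. U. Feige. On maximizing welfare when utility functions are subadditive. *SIAM Journal on Computing*, 2009.
6. U. Feige. From multi-allocations to allocations, with subadditive valuations. arXiv:2506.21493.
7. U. Feige. On best of both worlds allocations with subadditive valuations. arXiv:2609.33588.
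8. U. Feige, V. Grinberg. Fair allocations with subadditive and XOS valuations. 2025.
9. U. Feige, S. Huang. Concentration and maximin fair allocations for subadditive valuations. arXiv:2502.13541.
10. M. Ghodsi, M. HajiAghayi, M. Seddighin, S. Seddighin, H. Yami. Fair allocation of indivisible goods: beyond additive valuations. *Artificial Intelligence*, 2022.
11. P. Kulkarni, R. Mehta, P. Shahkar. Online fair division: towards ex-post constant MMS guarantees. 2025.
12. B. Li, A. Sun. Toward constant-factor maximin share guarantees for subadditive valuations. arXiv:2611.05073.
13. H. Li, F. Wang, X. Wu. Randomized algorithm for MMS allocation of chores with online agent arrivals. arXiv:2610.15443.
14. C. MacRury, R. Neogi, K. Pashkovich, S. Singla, S. M. Sundaram, C. Swamy. Efficient algorithms for online subadditive combinatorial allocations. arXiv:2610.09050.
15. M. Seddighin, S. Seddighin. Improved maximin guarantees for subadditive and fractionally subadditive fair allocation problem. AAAI 2022.
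16. M. Seddighin, S. Seddighin. Beating the logarithmic barrier for the subadditive maximin share problem. arXiv:2506.05613.
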